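\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{defn}{{\bf Definition}}[section]
\newtheorem{eg}[defn]{{\bf Example}}
\newtheorem{lemma}[defn]{{\bf Lemma}}
\newtheorem{prop}[defn]{{\bf Proposition}}
\newtheorem{theo}[defn]{{\bf Theorem}}
\newtheorem{cor}[defn]{{\bf Corollary}}
\newtheorem{remark}[defn]{{\bf Remark}}

\newcommand{\sys}{\operatorname{sys}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{Systolic volume of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\hrule

\begin{abstract}
We define the weight $\omega(M)$ of a closed hyperbolic 3-manifold $M$ as the least mass of a measure which gives
mass at least one to the unit neighborhood of every non-contractible loop. We prove that the systolic volume of an
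orientable $M$ is comparable to $\omega(M)/\log^2(2+\vol M)$, with constants depending only on a lower bound for
the injectivity radius. In particular, a regular $k$-fold cover $M'$ of a fixed manifold has systolic volume of
order $k/(\sys(M')\log^2k)$. We also prove that the cyclic $k$-fold covers of a closed orientable hyperbolic
manifold of any dimension $n\geq 3$ have systolic volume of order $k/\log^2k$. This settles, for hyperbolic
manifolds, Gromov's problem on the growth of systolic volume in cyclic covers. The earlier bounds were
$k/\log^nk$ and $k/\log k$. For the lower bound we read relations of the fundamental group from the strata of
codimension two of a decomposition of $M$. For the upper bound we construct a metric from a weighted colored graph.
\end{abstract}

\noindent {\small {\em MSC 2020\,:} Primary 53C23. Secondary 57K32, 57Q15, 05C15.}

\medskip

\hrule

\section{Introduction and Results}

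The {\em systole} $\sys(M,g)$ of a closed Riemannian $n$-manifold is the least length of a non-contractible loop.
The {\em systolic volume} of $M$ is
$$
\sigma(M) := \inf_g \frac{\vol(M,g)}{\sys(M,g)^n},
$$
where $g$ runs over all Riemannian metrics. Throughout, $M$ is closed, connected and oriented. If $M$ is
hyperbolic, then $\vol M$ and $\sys(M)$ refer to the hyperbolic metric. We write $a\asymp b$ if $a/b$ lies between
two positive constants. The systolic volume of a surface of genus $k\geq 2$ is of order $k/\log^2k$
(\cite{gr83, bs94}). In all dimensions, Gromov's bound in terms of simplicial volume \cite[6.4.D$'$]{gr83} gives
the following.

\begin{prop}[Gromov] \label{prop:gromov}
If $M$ is a hyperbolic $n$-manifold of volume $V$, then $\sigma(M)\geq c_nV/\log^n(2+V)$.
\end{prop}

The hyperbolic metric attains this order when its systole is of order $\log V$, as happens for principal congruence
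covers (see \cite{ksv07} for $n=3$). This leaves the problem of finding the order of $\sigma(M)$ for the other
hyperbolic manifolds. Chen \cite{ch21} related $\sigma(M)$ to the size of triangulations of $M$.

Cyclic covers are the basic test case. Gromov proposed in \cite{gr96} to study their systolic volume as a function
of the degree $k$. Babenko and Balacheff proved that it is sublinear \cite{bb05}, and their later method gives the
upper bound $Ck/\log k$ \cite{bb15}. Babenko and Sabourau \cite{bs24} showed that the homology class $k[M]$ of a
hyperbolic $n$-manifold has systolic volume of order $k/\log^nk$. This does not decide the problem for a given
cover $M'$, because a cycle representing $k[M]$ need not lift to $M'$.

Our approach resembles in outline the method of Basak and Datta \cite{bd14}. By Gagliardi \cite{ga79}, the cells of
codimension two in a colored pseudotriangulation yield a presentation of the fundamental group. Basak and Datta
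charge each relation to the part of the colored graph which produces it, and so bound the size of the graph from
below by a weight of the group. They then reverse the process and build a colored graph from data of least
weight. We also give a lower bound and a construction, with volume in place of the number of facets. The weight suited to this problem is
the following.

\begin{defn} \label{def:weight}
{\rm Let $M$ be a hyperbolic 3-manifold. A Borel measure $\mu$ on $M$ is {\em admissible} if
$\mu(N_1(\gamma))\geq 1$ for every non-contractible closed curve $\gamma$, where $N_r$ denotes the open
$r$-neighborhood. The {\em weight} $\omega(M)$ is the infimum of $\mu(M)$ over all admissible $\mu$.}
\end{defn}

\begin{lemma} \label{lemma:range}
Let $M$ be a hyperbolic $3$-manifold of volume $V$ and injectivity radius at least $\varepsilon$. Then
$cV/\log(2+V)\leq\omega(M)\leq CV$, where $c, C>0$ depend only on $\varepsilon$.
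\end{lemma}

Our main result says that the weight determines the order of the systolic volume.

\begin{theo} \label{theorem:main}
Let $M$ be a hyperbolic $3$-manifold of volume $V$ and injectivity radius at least $\varepsilon$. Then, with
constants depending only on $\varepsilon$,
$$
\sigma(M)\asymp\frac{\omega(M)}{\log^2(2+V)}.
$$
\end{theo}

\begin{cor} \label{cor:regular}
Let $M'$ be a connected regular $k$-fold cover of a hyperbolic $3$-manifold $M$. Then, with constants depending
only on $M$,
$$
\sigma(M')\asymp\frac{k}{\sys(M')\,\log^2(1+k)}.
$$
\end{cor}

Let $M_{\leq L}$ be the set of points of $M$ lying on a non-contractible loop of length at most $L$. A sequence
$M_j$ {\em Benjamini--Schramm converges} to $\HH^3$ if $\vol((M_j)_{\leq L})/\vol M_j\to 0$ for every $L$
(cf. \cite{abb17}).

\begin{cor} \label{cor:bs}
Let $M_j$ be hyperbolic $3$-manifolds with volumes $V_j\to\infty$ and injectivity radii bounded away from zero.
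Then $\sigma(M_j)=o(V_j/\log^2V_j)$ if and only if $M_j$ Benjamini--Schramm converges to $\HH^3$.
\end{cor}

For cyclic covers we obtain the answer in every dimension.

\begin{theo} \label{theorem:cyclic}
Let $M$ be a hyperbolic $n$-manifold, $n\geq 3$, and let $\phi\colon\pi_1(M)\to\ZZ$ be onto. Let $M_k$ be the cover
corresponding to $\phi^{-1}(k\ZZ)$. Then $\sigma(M_k)\asymp k/\log^2(1+k)$, with constants depending only on $M$
and $\phi$.
\end{theo}

\begin{remark}
{\rm Take an arithmetic hyperbolic 3-manifold with positive first Betti number. Its cyclic covers and its principal
congruence covers of the same degree $k$ have systolic volumes of orders $k/\log^2k$ and $k/\log^3k$. So systolic
volume is not comparable to any function of hyperbolic volume, even within a commensurability class. We do not
treat injectivity radii tending to zero, and we do not prove an analogue of Theorem \ref{theorem:main} for all
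hyperbolic manifolds of dimension $n\geq 4$.}
\end{remark}

The proofs use several known ideas. The lower bound uses Papasoglu's nearly minimal separating sets
\cite{pa20}, as developed by Nabutovsky \cite{na22} and Alpert \cite{al26}, together with the region growing of
Leighton and Rao \cite{lr99}. Bounding the contribution of a relation by the area of geodesic triangles goes back
to Cooper \cite{co99}. In the upper bound we remove the interiors of the facets and join their boundaries by thin
tubes. This is the idea of Babenko and Balacheff \cite{bb15}. We add to it a variable scale and a random
displacement of the faces of codimension two.

\section{Preliminaries}

From now on $n\geq 3$ and $G=\pi_1(M)$. The letters $c, C$ denote positive constants which may change from line to
line. Unless stated otherwise, they depend only on $n$ and on the parameters $D$ and $\varepsilon$ of the statement
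being proved.

\subsection{Colored Graphs}

Let $K$ be the barycentric subdivision of a triangulation of $M$. Give the barycenter of an $i$-simplex the color
$i\in\{0,\dots,n\}$. The {\em dual graph} $\Gamma$ has the facets of $K$ as vertices. For a facet $v$, let $a_i(v)$
be its vertex of color $i$, and let $\tau_iv$ be the other facet containing the face opposite to $a_i(v)$. The edge
of $\Gamma$ joining $v$ and $\tau_iv$ has color $i$. Since $M$ is orientable, $\Gamma$ is bipartite. Its bicolored
cycles correspond to the faces of $K$ of codimension two. The facets along a path which avoids the color $i$ all
have the same vertex of color $i$. See \cite{fgg86} for these facts.

\subsection{Bounded Triangulations}

A triangulation $T$ of a hyperbolic manifold $M=\HH^n/G$ is {\em $D$-bounded} if each vertex lies in at most $D$
simplices, each lift of a simplex has diameter at most $D$, and each unit ball of $\HH^n$ contains at most $D$
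lifted vertices. The number of facets is then comparable to $\vol M$. The lift of $T$ to a finite cover is again
$D$-bounded. If the injectivity radius is at least $\varepsilon$, where $\varepsilon\leq 1$, then the Delaunay
triangulation of a small generic perturbation of a maximal $\varepsilon/10$-separated set is $D$-bounded for some
$D=D(n,\varepsilon)$.

In the hyperboloid model, a convex combination of points of $\HH^n$ can be normalized to a point of $\HH^n$. We
call this point their {\em weighted mean}. It lies in their convex hull and is equivariant under isometries.

\subsection{Weight of Triangulations}

Let $T$ be a triangulation of an aspherical $n$-manifold $M$. A subcomplex $E$ of the $(n-2)$-skeleton is {\em
essential} if $H_{n-2}(E;\mathcal A)\to H_{n-2}(M;\mathcal A)$ is non-zero for some $G$-module $\mathcal A$.

\begin{defn} \label{def:weightT}
{\rm The {\em weight} $\omega(T)$ is the least value of $\sum_e w(e)$, over non-negative functions $w$ on the
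$(n-2)$-simplices such that $\sum_{e\subseteq E}w(e)\geq 1$ for every essential $E$.}
\end{defn}

If $n=3$, then $E$ is essential if and only if it contains a non-contractible cycle. Indeed, a cycle representing
$\gamma\neq 1$ gives a generator of $H_1(M;\ZZ[G/\langle\gamma\rangle])=H_1(\langle\gamma\rangle;\ZZ)$. If there is
no such cycle, then $E$ lifts to the contractible universal cover.

Call an open subset of $M$ {\em trivial} if the universal covering is trivial over it. The next lemma is a standard
use of the Berstein--Schwarz class (cf. \cite{dr09}).

\begin{lemma} \label{lemma:obstruction}
Let $E$ be essential and let $h\colon E\to M$ be homotopic to the inclusion, with $h(E)$ a polyhedron. Let $U$ be
an open set whose inclusion in $M$ is homotopic to a map into $M\setminus h(E)$. Then $M\setminus U$ cannot be
covered by $n-2$ trivial open sets.
\end{lemma}

\begin{proof}
Let $I$ be the kernel of the augmentation $\ZZ G\to\ZZ$, and let $\beta\in H^1(M;I)$ be the coboundary of
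$1\in H^0(M;\ZZ)$. The class $\beta$ vanishes on trivial open sets. For any module $\mathcal B$, cap product with
$\beta$ is, up to sign, the connecting map $H_j(M;\mathcal B)\to H_{j-1}(M;I\otimes\mathcal B)$. It is injective
for $j\geq 1$, because $M$ is aspherical and $\ZZ G\otimes\mathcal B$ is an induced module.

Let $0\neq z\in H_{n-2}(M;\mathcal A)$ come from $E$, and let $u\in H^2(M;\mathcal A)$ be its Poincar\'e dual. Then
$\beta^{n-2}\cap z\neq 0$, so $\beta^{n-2}\cup u\neq 0$. Since $z$ is carried by $h(E)$, the class $u$ vanishes on
$M\setminus h(E)$, and hence on $U$. A cover as in the statement would therefore make this cup product zero.
\end{proof}

\subsection{Systolic Volume}

A {\em polyhedral metric} on a polyhedron is a compatible choice of Riemannian metrics on the simplices of a
triangulation. We need the following consequence of the homological invariance of systolic volume; see
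\cite{ba06, br08} and \cite[Theorem I]{bb15}.

\begin{prop}[Babenko, Brunnbauer, Babenko--Balacheff] \label{prop:comparison}
Let $Z$ be a closed connected oriented pseudomanifold of dimension $n\geq 3$ with a polyhedral metric. If $Z$ has
a map of degree one to a non-simply connected $n$-manifold $M$, then $\sigma(M)\leq\vol(Z)/\sys(Z)^n$.
\end{prop}

\section{A lower bound from the weight}

\begin{theo} \label{theorem:lower}
If $T$ is a $D$-bounded triangulation of a hyperbolic $n$-manifold $M$, then
$$
\omega(T)\leq C\,\sigma(M)\log^2(2+\sigma(M)).
$$
\end{theo}

We first prove a lemma about the hyperbolic metric. Move each vertex of $T$ independently, by replacing a lift of
it with a uniformly random point of the unit ball about that lift, and extend equivariantly. Weighted means then
give a random map $h\colon M\to M$, homotopic to the identity, which takes each simplex to a geodesic simplex.
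Write $\tilde h$ for its lift.

\begin{lemma} \label{lemma:hull}
Let $Q$ be the convex hull of at most four points of $\HH^n$. The expected number of lifted $(n-2)$-simplices $e$
with $\tilde h(e)\cap Q\neq\emptyset$ is at most $C$. It is zero if $Q$ is a segment or a point.
\end{lemma}

\begin{proof}
The simplex $\tilde h(e)$ lies in the ball $B_e$ of radius $D+1$ about a vertex of $e$. These balls have bounded
overlap. Use the Klein model centered at that vertex. On $B_e$, Euclidean and hyperbolic measures are comparable,
and the vertices of $\tilde h(e)$ have a bounded joint density.

Let $Q'$ be a convex set of dimension at most $j$, and let $e'$ be an $(n-j)$-face of $e$. Fix the differences
between the vertices of $\tilde h(e')$. The translations which make this simplex meet $Q'\cap B_e$ form a Minkowski
difference, of volume at most $C\vol_j(Q'\cap B_e)$. Integrating over the differences gives
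\begin{align} \label{eq:hit}
\Pr[\tilde h(e')\cap Q'\neq\emptyset]\leq C\vol_j(Q'\cap B_e).
\end{align}

An extreme point of $\tilde h(e)\cap Q$ cannot be interior both to an $(n-2)$-simplex and to a 3-simplex. So, if
this intersection is non-empty, either $\tilde h(e)$ meets one of the at most four triangles of $Q$, or an
$(n-3)$-face of $\tilde h(e)$ meets $Q$. Apply \eqref{eq:hit} with $j=2$ and $j=3$, and sum over $e$. Geodesic
triangles have area at most $\pi$ and geodesic tetrahedra have volume less than $2$. For a segment these areas and
volumes vanish.
\end{proof}

Now let $g$ be any Riemannian metric on $M$. Put $R=2n+1$ and rescale so that $\sys(M,g)=10R$. For the rest of this
section, distances $d$, open neighborhoods $B(A,r)$ and $m$-dimensional measures $|\cdot|_m$ refer to $g$.

For each $a\in M$, fix a smooth function $d_a$ with $|d_a-d(a,\cdot)|<1/2$ and $|\nabla d_a|\leq 2$. A {\em smooth
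ball} is a set $\{d_a<t\}$ with $1/2\leq t\leq 4R$, and its {\em sphere} is $\{d_a=t\}$. A finite family of smooth
balls is {\em generic} if, at each point, the differentials defining the spheres through that point are linearly
independent. By Sard's theorem, a generic family stays generic when $\{d_a<t\}$ is added, for almost every $t$.

A {\em list} is a finite sequence $L=(B_1,B_2,\dots)$ of smooth balls covering $M$. Let $a_j$ and $S_j$ be the
center and the sphere of $B_j$. The {\em wall} of $L$ is the compact set
$$
\partial L:=\bigcup_j\big(S_j\setminus(B_1\cup\dots\cup B_{j-1})\big).
$$
Fix lifts $\tilde a_j$. The balls $B(\gamma\tilde a_j,5R)$, $\gamma\in G$, are disjoint. For $\tilde x$ over $x$,
put $s_L(\tilde x)=\gamma$ if $B_j$ is the first ball containing $x$ and $\tilde x\in B(\gamma\tilde a_j,5R)$. The
map $s_L\colon\widetilde M\to G$ is equivariant. It is locally constant away from the lift of $\partial L$, so
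$M\setminus\partial L$ is trivial. Near a point lying on only one sphere of $L$, it takes at most two values.

\begin{lemma} \label{lemma:cut}
Let $\mathcal F$ be a generic family, $1\leq m\leq n$ and $\delta>0$. Let $Y$ be a compact set, each point of which
lies on at least $n-m$ spheres of $\mathcal F$. Then there is a list $L$, with $\mathcal F\cup L$ generic, such
that
$$
|Y\cap\partial L\cap B(A,r)|_{m-1}\leq 12\log(1+\#A)\,|Y\cap B(A,r+2)|_m+\delta
$$
for all non-empty finite sets $A\subseteq M$ and all $0<r\leq 4R-2$.
\end{lemma}

\begin{proof}
Among the lists with $\mathcal F\cup L$ generic, choose one for which $|Y\cap\partial L|_{m-1}$ is within $\delta$
of the infimum. Let $A=\{a_1,\dots,a_p\}$, $\alpha=|Y\cap B(A,r+2)|_m$ and $l=\lceil\log_2(1+p)\rceil$. We choose
new smooth balls $B_j=\{d_{a_j}<t_j\}$ one by one, with $t_j\in J:=[r+1/2,r+3/2]$. Thus
$B(a_j,r)\subseteq B_j\subseteq B(a_j,r+2)$.

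Put $Y_j=Y\setminus(B_1\cup\dots\cup B_{j-1})$ and $v(t)=|Y_j\cap\{d_{a_j}<t\}|_m$. On $J$, the non-decreasing
function $v+\alpha/p$ lies between $\alpha/p$ and $(1+p)\alpha/p$. Divide $J$ into $l$ equal intervals. On one of
them, say $[u,u']$, this function at most doubles, so $v(u')-v(u)\leq v(u)+\alpha/p$. The set $Y$ lies in a finite
union of $m$-dimensional submanifolds. By the coarea formula, a set of $t_j\in[u,u']$ of positive measure satisfies
$$
|Y_j\cap\{d_{a_j}=t_j\}|_{m-1}\leq 2l\,\big(|Y_j\cap B_j|_m+\alpha/p\big).
$$
Choose such a $t_j$ which keeps the whole family generic. The sets $Y_j\cap B_j$ are disjoint, so these $p$ slices
have total measure at most $4l\alpha\leq 12\alpha\log(1+p)$.

Let $L'$ consist of $B_1,\dots,B_p$ followed by $L$. Then $Y\cap\partial L'$ lies in the union of these slices and
$(Y\cap\partial L)\setminus B(A,r)$. Comparing $L$ with $L'$ gives the inequality.
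\end{proof}

\noindent {\em Proof of Theorem} \ref{theorem:lower}. Let $W=\vol(M,g)$ and $\delta=10^{-n-1}$. It suffices to show
that $\omega(T)\leq CW\log^2(2+W)$.

Call $x$ {\em thick} if $|B(x,R)|_n\geq\delta$, and {\em thin} otherwise. Let $A$ be a maximal set of thick points
at mutual distances at least $2R$, and put $\Omega=B(A,3R)$. Then $\#A\leq W/\delta$, and $B(x,R)\subseteq\Omega$
for every thick $x$.

Apply Lemma \ref{lemma:cut} to $M$ to get a list $L_1$, and then to $\partial L_1$ to get a list $L_2$. Put
$Y=\partial L_1\cap\partial L_2$ and $s_i=s_{L_i}$. We use the two resulting inequalities with the set $A$ and with
single points. Since $12\log 2<9$, and $W\geq\delta$ whenever $A\neq\emptyset$, we get
\begin{align}
|Y\cap\Omega|_{n-2}&\leq CW\log^2(2+W), \label{eq:thick}\\
|Y\cap B(x,R-4)|_{n-2}&\leq 100\,\delta \quad\mbox{for thin } x. \label{eq:thin}
\end{align}

Let $Y'$ be the set of points of $Y$ lying on at least three spheres of $L_1\cup L_2$. It is compact and
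$|Y'|_{n-2}=0$. For $y\in Y\setminus Y'$, let $\Sigma(\tilde y)\subseteq G$ be the set of values which $s_1$ or
$s_2$ takes in every neighborhood of $\tilde y$. It has at most four elements. The elements $s_1^{-1}s_2$ play the
role of generators, and $\Sigma(\tilde y)$ records the relation of length four read around $y$.

Fix $o\in\HH^n$ and let $Q(\tilde y)$ be the hyperbolic convex hull of $\Sigma(\tilde y)\,o$. For an
$(n-2)$-simplex $e$ of $T$, put
$$
P_e=Y'\cup\{y\in Y\setminus Y' \, : \, Q(\tilde y)\mbox{ meets a lift of } h(e)\}.
$$
This set is compact, because $\Sigma(\tilde y')\subseteq\Sigma(\tilde y)$ for $\tilde y'$ near $\tilde y$. By Lemma
\ref{lemma:hull}, we can fix $h$ so that no lift of any $h(e)$ meets a segment $[\gamma o,\gamma'o]$,
$\gamma,\gamma'\in G$, and
\begin{align} \label{eq:sum}
\sum_e|P_e\cap\Omega|_{n-2}\leq C\,|Y\cap\Omega|_{n-2}.
\end{align}
Let $E$ be an essential subcomplex. We may assume that it is a union of $(n-2)$-simplices. Put
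$P=\bigcup_{e\subseteq E}P_e$ and $U=M\setminus P$.

\medskip

\noindent {\em Claim $1$.} The inclusion of $U$ in $M$ is homotopic to a map into $M\setminus h(E)$.

\smallskip

For $y\in Y\setminus P$, choose $0<r_y<1$ such that $B(y,r_y)\subseteq U$ and both $s_1$ and $s_2$ take values in
$\Sigma(\tilde y)$ on $B(\tilde y,2r_y)$. The sets $U\setminus\partial L_1$, $U\setminus\partial L_2$ and
$B(y,r_y)$ cover $U$. On their preimages we have locally constant equivariant maps to $G$, namely $s_1$, $s_2$, and
the map equal to $s_1(\tilde y)$ on each $B(\tilde y,r_y)$. Take a subordinate locally finite partition of unity.
Let $f(\tilde x)$ be the corresponding weighted mean of the points $s(\tilde x)\,o$, where $s$ runs over these maps.

If $\tilde x$ is in none of the balls, then $f(\tilde x)$ lies on a segment $[\gamma o,\gamma'o]$. Otherwise, either
no ball has positive weight at $\tilde x$, with the same conclusion, or there is a largest such ball
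$B(\tilde y,r_y)$. In the latter case, $\tilde x$ and the centers of all balls of positive weight lie in
$B(\tilde y,2r_y)$, so $f(\tilde x)\in Q(\tilde y)$. Thus $f$ misses the preimage of $h(E)$. The hyperbolic
geodesics from $\tilde x$ to $f(\tilde x)$ give an equivariant homotopy. This proves Claim 1.

\medskip

\noindent {\em Claim $2$.} $|P\cap\Omega|_{n-2}>100\,\delta$.

\smallskip

Suppose not. Together with \eqref{eq:thin}, this gives $|P\cap B(x,R-4)|_{n-2}\leq 100\,\delta$ for every $x\in M$.
Apply Lemma \ref{lemma:cut} successively to $P$, $P\cap\partial L_3$, and so on, to get lists $L_3,\dots,L_n$. Each
step reduces the radius by $2$ and multiplies the bound by at most $10$. Hence
$P\cap\partial L_3\cap\dots\cap\partial L_n$ has at most $10^n\delta<1$ points in each $B(x,1)$, and so is empty.
Thus $P$ is covered by the $n-2$ trivial sets $M\setminus\partial L_j$, $3\leq j\leq n$. This contradicts Claim 1
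and Lemma \ref{lemma:obstruction}, and proves Claim 2.

\medskip

By Claim 2, the function $w(e)=|P_e\cap\Omega|_{n-2}/(100\,\delta)$ satisfies the condition of Definition
\ref{def:weightT}. The theorem follows from \eqref{eq:thick} and \eqref{eq:sum}. \hfill $\Box$

\section{Metrics from weighted colored graphs}

The result of this section does not need a hyperbolic metric.

\begin{theo} \label{theorem:upper}
Let $T$ be a triangulation of a non-simply connected $n$-manifold $M$ in which each vertex lies in at most $D$
simplices. Let $N$ be the number of facets of its barycentric subdivision. Let $w\geq 0$ be a function on the edges
of $T$ whose sum over every non-contractible cycle is at least $1$. Then
$$
\sigma(M)\leq C\left(\frac{\sum_e w(e)^{n-2}}{\log^2N}+\frac{N}{\log^nN}\right).
$$
\end{theo}

We may assume that $w\leq 1$. We may also assume that $N$ is large, since Proposition \ref{prop:comparison}, applied
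to $T$ with equilateral simplices, gives $\sigma(M)\leq CN$. Let $K$ be the barycentric subdivision, let $\Gamma$ be
its dual graph, and put $q=\log N$.

We first turn $w$ into a slowly varying scale. Let $\Lambda$ be twice the largest degree in the 1-skeleton of $K$.
For a vertex $a$ of $K$, let $d_K(a,e)$ be its distance in this 1-skeleton from the barycenter of $e$. Let
$\rho(a)$ be the least power of $2$ which is at least $1$ and at least $q\max_e w(e)\Lambda^{-d_K(a,e)}$. Then
$1\leq\rho\leq 2q$, and the values at adjacent vertices differ by a factor of at most $2\Lambda$. For a facet $v$,
put $\rho(v)=\rho(a_n(v))$. Summing a geometric series, we get
\begin{align} \label{eq:rhosum}
\sum_v\rho(v)^{n-2}\leq C\Big(N+q^{n-2}\sum_e w(e)^{n-2}\Big).
\end{align}
Suppose a cycle $\gamma$ of $\Gamma$ is non-contractible in $M$. The union of the $n$-simplices of $T$ containing
its facets contains a non-contractible cycle of $T$. Each edge $e$ of that cycle satisfies
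$w(e)\leq\Lambda\rho(v)/q$ for some $v\in\gamma$ lying in an $n$-simplex through $e$. Therefore
\begin{align} \label{eq:rhocycle}
\sum_{v\in\gamma}\rho(v)\geq cq.
\end{align}

\begin{eg}[{\bf The space \boldmath{$Z$}}] \label{eg:Z}
{\rm Take two disjoint copies of $\Gamma$, with the same function $\rho$. A facet now means a vertex of either copy.
Let $\Delta=\{x\in\mathbb R^{n+1} : x_i\geq 0,\ \sum x_i=1\}$ and $S=\partial\Delta$. Let $r(x)$ be the third
smallest coordinate of $x$, counted with multiplicity. This function is 1-Lipschitz.

\smallskip

\noindent {\bf The skeleton.} For each bicolored cycle, choose a number in $[-1/2,1/2]$. For $i<j$, let
$\theta_{ij}(v)$ be the number of the $ij$-colored cycle through $v$, and put $\theta_{ji}(v)=-\theta_{ij}(v)$.
Define
$$
f^v_{ij}(x)=x_i-x_j-\theta_{ij}(v)\,r(x),\qquad
F_i(v)=\{x\in S \, : \, f^v_{ij}(x)\leq 0 \mbox{ for all } j\neq i\}.
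$$
Each $f^v_{ij}$ is 2-Lipschitz, and $f^v_{ij}=f^{\tau_iv}_{ij}$. So $F_i(v)=F_i(\tau_iv)$. Let $X$ be obtained from
the spheres $\{v\}\times S$ by identifying $(v,x)$ with $(\tau_iv,x)$ for $x\in F_i(v)$.

The space $X$ is homeomorphic to two copies of the $(n-1)$-skeleton of $K$. To see this, consider the part of $S$
where $r>0$ and $x_i,x_j$ are the two smallest coordinates. A point there is determined by
$u=(x_i-x_j)/r\in[-1,1]$ and by the ratios $x_l/r$, $l\neq i,j$. In this part, $F_i(v)$ is given by
$u\leq\theta_{ij}(v)$, $F_j(v)$ is given by $u\geq\theta_{ij}(v)$, and the other $F_l(v)$ are absent. Reparametrize
$u$ by the homeomorphism of $[-1,1]$ which takes $\theta_{ij}(v)$ to $0$ and is linear on both sides of it. Extend
by the identity on $\{r=0\}$. This gives homeomorphisms of $S$ which take $F_i(v)$ to $\{x_i=0\}$ and respect the
identifications.

\smallskip

\noindent {\bf The scale.} The open sets $O_i=\{x\in\Delta : x_i>\frac12\max_jx_j\}$ cover $\Delta$. Since
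$x_i\leq r/2$ on $F_i(v)$, we have $F_i(v)\cap O_i=\emptyset$. Fix a piecewise linear partition of unity $\chi_i$
subordinate to this cover. Fix $0<\eta<1$ such that each subset of diameter at most $\eta$ lies in some $O_i$. Put
$$
\rho_v(x)=\sum_i\chi_i(x)\,\rho(a_i(v)),\qquad H_v(x)=1+\rho_v(x)\,r(x).
$$
Then $\rho_v\asymp\rho(v)$ and $|d\rho_v|\leq C\rho_v|dx|$. Also, $\rho_v=\rho_{\tau_iv}$ on $F_i(v)$.

\smallskip

\noindent {\bf Tubes and caps.} Two vertices of $\Gamma$ are in the same {\em class} if they lie on the same side
of the bipartition and have the same vector $(\rho(a_0(v)),\dots,\rho(a_n(v)))$. Choose a partial matching between
the two copies of $\Gamma$ which preserves classes. Join each matched pair of spheres by a {\em tube}
$S\times[0,1]$, attached by the identity of $S$ at both ends, with the metric
$$
\rho_v(x)^2|dx|^2+H_v(x)^{-2}ds^2.
$$
Fill each unmatched sphere by a {\em cap} $\Delta$ with the metric $\rho_v(x)^2|dx|^2$. Let $Z$ be the component of
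the resulting space which contains the first copy of the skeleton.

Topologically, we have removed balls from $M$ and from its mirror image, and joined their boundaries in pairs. So
$Z$ is a closed oriented manifold with a polyhedral metric. It has a map of degree one to $M$. This map is the
homeomorphism above on the first skeleton, and takes the cap or half-tube at each facet of the first copy onto that
facet, with the middle sphere of a tube going to the barycenter. It takes the other half-tubes to paths and the rest
of the second copy to a point.

The set $\{r=0\}$ has codimension two in $S$, and $\int_S dx/r<\infty$. So the tube at $v$ has volume
\begin{align} \label{eq:tube}
\int_S\frac{\rho_v^{\,n-1}}{1+\rho_vr}\,dx\leq C\rho(v)^{n-2}.
\end{align}
A cap has volume at most $Cq^n$.}
\end{eg}

On the union of $X$ and the tubes, $x$, $\rho$ and $H$ are well-defined continuous functions. A path there has
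length at least $\int\rho\,|dx|$. Hence $\rho$ and $H$ are $C_1$-Lipschitz along paths, for some
$C_1=C_1(n,D)\geq 1$.

Call two facets {\em neighbors} if they lie in the same copy and have a common vertex. Let $\dist$ be the distance
for this relation, and let $D_1\geq 2$ bound the number of neighbors of a facet. Put $\ell=c_1q$, where $c_1>0$ is a
sufficiently small constant. Since $N$ is large, $\ell\geq 1$.

We now describe the patterns of tubes which can carry a short loop. For each power $t\geq 1$ of $2$, fix a maximal
$1/t$-separated set $\mathcal N(t)\subseteq S$. A {\em plan} is a finite sequence of triples $(\rho_b,z_b,l_b)$,
where $\rho_b\in[1,2q]$ is a power of $2$, $z_b\in\mathcal N(\rho_b)$, and the $l_b$ are positive integers with
$\sum_bl_b\leq 6C_1\ell$. For consecutive triples we require that
\begin{align} \label{eq:plan}
\rho_{b+1}\leq 5C_1l_b, \quad\mbox{or else}\quad
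\rho_b/2\leq\rho_{b+1}\leq 2\rho_b \ \mbox{ and }\ |z_{b+1}-z_b|\leq 5l_b/\rho_b.
\end{align}
There are at most $Cq^{n-1}$ choices of $(\rho_1,z_1)$, and at most $Cl_b^{n-1}$ choices of
$(\rho_{b+1},z_{b+1})$ given the preceding triple. So there are at most $q^{n-1}e^{C\ell}$ plans.

Given a plan, put $H_b=\lceil 1+\rho_br(z_b)\rceil$. Divide the integers $1,\dots,\sum_bH_b$ into consecutive {\em
blocks} of sizes $H_1,H_2,\dots$. Note that $\sum_bH_b\leq Cq^2$. A facet $v$ is {\em clear} for block $b$ if
$$
l_b\leq H_b/(8C_1) \quad\mbox{and}\quad |f^v_{ij}(z_b)|>6l_b/\rho_b \ \mbox{ for all } i\neq j.
$$
In this case $z_b$ lies in exactly one $F_i(v)$, and we call $\tau_iv$ the {\em successor} of $v$. The first
inequality implies $H_b\geq 8$, and hence
\begin{align} \label{eq:slow}
\rho_br(z_b)\geq 3H_b/4 \quad\mbox{and}\quad C_1l_b\leq\rho_b/2.
\end{align}

A {\em bad route} is a sequence of $p\geq 1$ distinct tubes, the $j$-th directed from a facet $u_j$ to a facet
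$v_j$, with the following properties.
\begin{enumerate}[(a)]
\item No two of $v_1,\dots,v_{p-1}$ are neighbors, and $v_p$ is within distance $1+\ell/\eta$ of one of
$u_1,v_1,\dots,v_{p-1}$.
\item $\sum_{j<p}(\dist(v_j,u_{j+1})-1)\leq\ell/\eta$.
\item There is a plan with $p\leq\sum_bH_b$ such that, whenever $j<p$ and $v_j$ is clear for the block containing
$j$, the facet $u_{j+1}$ is the successor of $v_j$.
\end{enumerate}

\begin{lemma} \label{lemma:systole}
If there is no bad route, then $\sys(Z)\geq c\ell$.
\end{lemma}

\begin{proof}
An arc through a cap can be replaced by an arc on its boundary at most $C$ times as long. So it suffices to rule
out a non-contractible loop $\lambda$ of length at most $\ell$, made of finitely many arcs, each in one sphere or one
tube.

Let $\Gamma^+$ be the two copies of $\Gamma$ with an extra edge for each tube. The loop gives a closed walk in
$\Gamma^+$. A {\em tube step} is an arc from one end of a tube to the other. A {\em step of color $i$} passes from
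the sphere of $v$ to the sphere of $\tau_iv$, at a moment when $x\in F_i(v)$. Spheres and tubes are simply connected
and the sets $F_i(v)$ are connected, so the walk determines the free homotopy class of $\lambda$.

At a repeated facet the walk splits into two closed walks, one of which is non-contractible in $Z$. Repeating this,
we get a simple cycle $\gamma$ of $\Gamma^+$ which is non-contractible in $Z$. Its steps form a subsequence of the
original steps. We do not alter $\lambda$, and each remaining step keeps its position on $\lambda$. By the choice of
$\eta$, we have the following.
\begin{itemize}
\item[$(*)$] On an arc of $\lambda$ with $\int|dx|\leq\eta$, the colored steps all avoid some one color.
\end{itemize}

\noindent {\em Case $1$:} $\gamma$ has no tube step. Then $\gamma$ is non-contractible in the $(n-1)$-skeleton of
$K$, and hence in $M$. Cut $\lambda$ into arcs with $\int|dx|=\eta$, allowing the last to be shorter. By $(*)$, the
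steps of $\gamma$ on one arc involve only facets with a common vertex, so there are at most $C$ of them. There are
at least two arcs, because the star of a vertex is contractible. On each arc, $\rho$ varies by a bounded factor, and
each arc except the last has length at least $c\rho$. The values of $\rho$ on the last two arcs are comparable. Thus
$\sum_{v\in\gamma}\rho(v)\leq C\ell$. For small $c_1$, this contradicts \eqref{eq:rhocycle}.

\smallskip

\noindent {\em Case $2$:} $\gamma$ has tube steps $(u_1,v_1),\dots,(u_m,v_m)$, in this order. These are distinct
tubes. Let $\lambda_j$ be the length of $\lambda$ between the $j$-th of them and the next, with indices modulo $m$.
Since $\rho\geq 1$, $(*)$ gives $\dist(v_j,u_{j+1})\leq 1+\lambda_j/\eta$. In particular,
$\dist(v_m,u_1)\leq 1+\ell/\eta$. Let $p$ be the first index such that $v_p$ is within distance $1+\ell/\eta$ of one
of $u_1,v_1,\dots,v_{p-1}$. The first $p$ tubes satisfy (a) and (b).

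To get a plan, we divide $\lambda$ into arcs, starting at the beginning of the first tube step of $\gamma$. Suppose
the $b$-th arc starts at the point $y_b$. Choose $\rho_b$ and $z_b$ with $\rho_b\leq\rho(y_b)<2\rho_b$ and
$|z_b-x(y_b)|\leq 1/\rho_b$. The arc contains the next $H_b$ tube steps of $\gamma$ and ends where the following one
begins. The last arc may contain fewer tube steps, and ends with the last of them. Let $l_b$ be the length of the
$b$-th arc, rounded up.

We have $H(y_b)\leq 3H_b$. If the $b$-th arc has length at most $1$, then $H\leq 4C_1H_b$ on it, so each of its tube
steps has length at least $1/(4C_1H_b)$. Hence every arc except the last has length at least $1/(4C_1)$. This gives
$\sum_bl_b\leq\ell+4C_1\ell+1\leq 6C_1\ell$.

If $C_1l_b>\rho_b/2$, then $\rho_{b+1}\leq 2\rho_b+C_1l_b\leq 5C_1l_b$. If $C_1l_b\leq\rho_b/2$, then
$\rho_b/2\leq\rho<5\rho_b/2$ on the $b$-th arc, and so
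\begin{align} \label{eq:near}
|x-z_b|\leq 3l_b/\rho_b
\end{align}
on that arc. The second alternative of \eqref{eq:plan} follows. So we have a plan.

Finally, suppose $j<p$ is in block $b$ and $v_j$ is clear for it, with $z_b\in F_i(v_j)$. By \eqref{eq:slow} and
\eqref{eq:near}, we have $f^{v_j}_{il}<0$ along the $b$-th arc for all $l\neq i$. So, on this arc, no step of a
color $l\neq i$ can leave $v_j$ or $\tau_iv_j$. Since $\gamma$ is simple, it goes from $v_j$ to $\tau_iv_j$ and then
takes a tube. Thus (c) holds. We have found a bad route, a contradiction.
\end{proof}

\begin{lemma} \label{lemma:random}
There are numbers $\theta_{ij}(v)$ and a matching, covering all the classes of size at least $\sqrt N$, with at most
$N^{3/4}$ bad routes.
\end{lemma}

\begin{proof}
Choose the numbers on the bicolored cycles uniformly in $[-1/2,1/2]$. In each class of size at least $\sqrt N$,
match the two copies by a uniformly random bijection. Make all these choices independently, and leave the other
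classes unmatched.

For $u\neq v$, put $\kappa(v,u)=(2D_1)^{1-\dist(v,u)}$. Then $\kappa\leq 1$ and $\sum_u\kappa(v,u)\leq 2D_1$. By
(b), a bad route satisfies $\prod_{j<p}\kappa(v_j,u_{j+1})\geq e^{-C\ell}$. So we may count routes with this product
as a weight, at the cost of a factor $e^{C\ell}$.

Fix a plan and $p\leq Cq^2$. If $l_b\leq H_b/(8C_1)$, then by \eqref{eq:slow} the inequality
$|f^v_{ij}(z_b)|\leq 6l_b/\rho_b$ confines $\theta_{ij}(v)$ to an interval of length at most $16l_b/H_b$. So, in all
cases, a given facet fails to be clear for block $b$ with probability at most $Cl_b/H_b$. For $j$ in block $b$, let
$\pi_j(v,u)$ be the probability that $v$ is not clear for $b$ or has successor $u$. Then
\begin{align} \label{eq:step}
\sum_{u\neq v}\kappa(v,u)\,\pi_j(v,u)\leq 1+Cl_b/H_b.
\end{align}
Block $b$ has $H_b$ elements, so the product of the right-hand sides over $j<p$ is at most $e^{C\ell}$.

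Consider a sequence of $2p$ distinct facets $u_1,v_1,\dots,u_p,v_p$ which satisfies (a), where $u_j$ and $v_j$ lie in
the two copies of a class of size $m_j\geq\sqrt N$. All these pairs are matched with probability at most
$\prod_j(m_j-p)^{-1}\leq 2\prod_jm_j^{-1}$. By (a), no two of $v_1,\dots,v_{p-1}$ lie on a common bicolored cycle.
So the condition in (c) holds for our plan with probability $\prod_{j<p}\pi_j(v_j,u_{j+1})$, independently of the
matching.

Now sum over these sequences, starting from the end. By (a), there are at most $pe^{C\ell}$ choices of $v_p$, and
$m_p^{-1}\leq N^{-1/2}$. For $j<p$, the sum over $u_{j+1}$ is bounded by \eqref{eq:step}, and the $m_j$ choices of
$v_j$ cancel the factor $m_j^{-1}$. There are at most $2N$ choices of $u_1$. Summing also over $p$ and over the
plans, we find that the expected number of bad routes is at most $Cq^{n+3}e^{C\ell}\sqrt N$. The constants here do
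not depend on $c_1\leq 1$. For small $c_1$ and large $N$, this is at most $N^{3/4}$.
\end{proof}

\noindent {\em Proof of Theorem} \ref{theorem:upper}. Take the data of Lemma \ref{lemma:random}, and delete one tube
of each bad route from the matching. No bad route remains. By Lemma \ref{lemma:systole}, the resulting space $Z$ has
systole at least $cq$.

There are at most $Cq^{n+1}$ classes, so there are at most $Cq^{n+1}\sqrt N+2N^{3/4}$ caps. Their total volume is at
most $CN$. By \eqref{eq:rhosum} and \eqref{eq:tube},
$$
\vol(Z)\leq C\Big(N+q^{n-2}\sum_ew(e)^{n-2}\Big).
$$
The theorem follows from Proposition \ref{prop:comparison}. \hfill $\Box$

\section{Proofs of Lemma \ref{lemma:range}, Theorems \ref{theorem:main}, \ref{theorem:cyclic} and Corollaries
\ref{cor:regular}, \ref{cor:bs}}

If the injectivity radius is at least $\varepsilon$, then each unit ball of $M$ has volume at least $c$. We use this
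several times.

\bigskip

\noindent {\em Proof of Lemma} \ref{lemma:range}. A constant multiple of the volume measure is admissible. This gives
the upper bound.

Using a maximal 1-separated set, divide $M$ into $m\leq CV$ Borel sets $Q_i$, each with a lift $\widetilde Q_i$
inside a unit ball of $\HH^3$. Let $\alpha$ be a geodesic segment of length $L$ with uniformly random initial unit
vector. It has a lift which starts in some $\widetilde Q_i$ and ends in some $\gamma\widetilde Q_j$. Let $p_i$,
$p_{ij}$ and $p_{ij\gamma}$ be the probabilities of $i$, of $(i,j)$ and of $(i,j,\gamma)$. A unit ball contains a
fraction at most $Ce^{-2L}$ of a sphere of radius $L$, so $p_{ij\gamma}\leq Ce^{-2L}p_i$.

Choose a second segment $\alpha'$, conditionally independent of $\alpha$ given $(i,j)$ and with the same conditional
distribution. The probability that it has the same $\gamma$ is
$$
\sum_{i,j,\gamma}p_{ij\gamma}^2/p_{ij}\leq Cme^{-2L},
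$$
where terms with $p_{ij}=0$ are omitted. This is at most $1/2$ for $L=\log(2+V)+C$. If the two elements differ, then
joining corresponding ends inside the two unit balls gives a non-contractible loop. Its unit neighborhood lies in
$N_3(\alpha)\cup N_3(\alpha')$.

Let $\mu$ be admissible. The segments $\alpha$ and $\alpha'$ have the same distribution, and each $\alpha(t)$ is
uniformly distributed in $M$. Covering $N_3(\alpha)$ by $L+1$ balls of radius $4$, we see that its expected mass is
at most $CL\mu(M)/V$. Hence $1/2\leq CL\mu(M)/V$, which is the lower bound. \hfill $\Box$

\bigskip

\noindent {\em Proof of Theorem} \ref{theorem:main}. Let $T$ be a $D$-bounded triangulation with $D=D(\varepsilon)$.

\medskip

\noindent {\em Claim.} $\omega(T)\asymp\omega(M)$.

\smallskip

If $\mu$ is admissible, then $w(e)=\mu(N_1(e))$ has sum at least $1$ on every non-contractible cycle. The sets
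$N_1(e)$ have bounded overlap, so $\omega(T)\leq C\omega(M)$.

Conversely, let $w$ be as in Definition \ref{def:weightT}. Let $\mu$ be the sum over $e$ of $w(e)$ times the volume
measure restricted to $N_{D+1}(e)$. Then $\mu(M)\leq C\sum_ew(e)$. If $\gamma$ is non-contractible, the union of the
closed simplices meeting $\gamma$ contains a non-contractible simple cycle of $T$. For each edge $e$ of this cycle,
$N_1(\gamma)\cap N_{D+1}(e)$ contains a unit ball. So $C\mu$ is admissible. This proves the claim.

\medskip

Theorem \ref{theorem:upper}, the claim and Lemma \ref{lemma:range} give
$$
\sigma(M)\leq C\left(\frac{\omega(M)}{\log^2(2+V)}+\frac{V}{\log^3(2+V)}\right)\leq\frac{C\omega(M)}{\log^2(2+V)}.
$$
The reverse inequality is clear if $\sigma(M)\geq\omega(M)$. Otherwise $\sigma(M)\leq CV$, and Theorem
\ref{theorem:lower} gives $\omega(M)\leq C\sigma(M)\log^2(2+V)$. \hfill $\Box$

\bigskip

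\noindent {\em Proof of Corollary} \ref{cor:regular}. The injectivity radius of $M'$ is at least that of $M$. So it
suffices to show that $\omega(M')\asymp k/s$, where $s=\sys(M')$.

A non-contractible loop through a point leaves the open ball of radius $s/2$ about that point. Hence its unit
neighborhood contains at least $s/4$ disjoint unit balls. So $C/s$ times the volume measure is admissible, and
$\omega(M')\leq Ck/s$.

Let $\gamma$ be a closed geodesic of length $s$. Distinct points of an orbit of the deck group are at distance at
least $\sys(M)$, so an orbit meets $N_1(\gamma)$ in at most $Cs$ points. Thus each point lies in at most $Cs$ of the
$k$ translates of $N_1(\gamma)$, counted with multiplicity. For admissible $\mu$, this gives $k\leq Cs\,\mu(M')$.
\hfill $\Box$

\bigskip

\noindent {\em Proof of Corollary} \ref{cor:bs}. By Theorem \ref{theorem:main}, the first condition says that
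$\omega(M_j)=o(V_j)$. Let $M$ be one of the $M_j$, of volume $V$, and let $L\geq 1$.

If a non-contractible loop passes through a point outside $M_{\leq L}$, then its unit neighborhood has volume at
least $cL$, as above. Otherwise its unit neighborhood lies in $M_{\leq L+2}$. Hence
$$
\omega(M)\leq C\big(V/L+\vol(M_{\leq L+2})\big).
$$
On the other hand, take a maximal $(L+2)$-separated subset of $M_{\leq L}$, and a non-contractible loop of length at
most $L$ through each of its points. These loops have disjoint unit neighborhoods. So
$\omega(M)\geq c_L\vol(M_{\leq L})$, where $c_L>0$ depends only on $L$. The corollary follows from these two
inequalities. \hfill $\Box$

\bigskip

\noindent {\em Proof of Theorem} \ref{theorem:cyclic}. Here the constants depend on $M$ and $\phi$. Fix a
triangulation of $M$, and let $T_k$ be its lift to $M_k$. All the $T_k$ are $D$-bounded for one $D$. Theorem
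\ref{theorem:upper} with $w\equiv 1$ gives the upper bound.

Represent $\phi$ by a smooth map to the circle. A regular fiber is Poincar\'e dual to $\phi$ and lifts to the
infinite cyclic cover. Let $z$ be a simplicial $(n-1)$-cycle in that cover which is homologous to this lift, and let
$z_k$ be its image in $M_k$. Then $[z_k]\neq 0$, because its image in $H_{n-1}(M;\ZZ)$ is non-zero.

Let $I$ be the augmentation ideal of $\pi_1(M_k)$. As in Lemma \ref{lemma:obstruction}, the connecting map takes
$[z_k]$ to a non-zero class in $H_{n-2}(M_k;I)$. By naturality, this class is carried by the support of $z_k$, and
hence by the $(n-2)$-skeleton $E$ of that support. So $E$ is essential, and so are its $k$ translates under the deck
group.

The number of simplices of $E$ is bounded independently of $k$, and the deck group acts freely on simplices. So each
simplex lies in at most $C$ of these translates. Therefore $\omega(T_k)\geq ck$. Theorem \ref{theorem:lower} now
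gives $k\leq C\sigma(M_k)\log^2(2+\sigma(M_k))$. Since $\sigma(M_k)\leq Ck$, we conclude that
$\sigma(M_k)\geq ck/\log^2(1+k)$. \hfill $\Box$

\end{document}
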